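# Puzzles with slopes: two-step flag varieties and the equivariant quantum K-theory of Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Buch's equivariant puzzle rule for two-step flag varieties to a family of rules in equivariant K-theory, one for each Weyl chamber of type $D_4$. Using two chambers in the same puzzle, we obtain a cancellation-free Littlewood–Richardson rule for the equivariant quantum K-theory of Grassmannians. This proves the equivariant positivity conjecture of Buch, Chaput, Mihalcea and Perrin for Grassmannians.

## 1. Introduction

Buch [Bu] proved a Graham-positive puzzle rule for the equivariant cohomology of two-step flag varieties, extending [KT] and [BKPT]. It specializes to a Littlewood–Richardson rule for the equivariant quantum cohomology of Grassmannians.

The strongest later extensions are due to Knutson and Zinn-Justin. They gave positive rules for the equivariant K-theory of two-step flag varieties and the non-equivariant K-theory of three-step flag varieties [KZ1]. They also treated motivic Segre classes [KZ2] and separated descents [KZ3]. The equivariant K-theory of Grassmannians had been settled in [PY, WZ].

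These results do not lift Buch's quantum rule to K-theory, because a quantum K-theoretic structure constant is a *difference* of Gromov–Witten invariants. For the quantum K-theory of Grassmannians, the following was known.

- Non-equivariantly, there are rules for multiplying by a row [BM] or a hook [Ha]. The signs of all structure constants were determined geometrically in [BCMP3].
- Equivariantly, there are positive Chevalley [BCMP2] and Pieri [FGLX] rules. Positivity in general is [BCMP2, Conjecture 2.2].
- Formulas for all structure constants, with cancellation, are given in [GKM].

To my knowledge, no positive rule for all the constants was known, even non-equivariantly. This paper proves three results.

- **Theorem A** is a rule in the equivariant K-theory of two-step flag varieties that depends on a *slope*. Its lowest-order part is Buch's theorem, and one choice of slope gives the structure sheaf constants computed in [KZ1].
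- **Theorem B**, the main result, is a cancellation-free rule for all equivariant quantum K-theoretic structure constants of Grassmannians. It comes from two-step puzzles with composite boundary labels and a slope that changes inside the puzzle.
- **Corollary C** is the positivity conjecture for Grassmannians.

I do not obtain an equivariant rule for three-step flag varieties.

The proof realizes puzzle labels as Lusztig root vectors in the Hall algebra of a quiver of type $E_6$. Several ideas are borrowed. The role of $D_4$ in two-step puzzles is from [KZ1]. Slopes come from K-theoretic stable envelopes and twisted motivic Chern classes [Ok, KW]. The shuffle product is of Feigin–Odesskii type, interpreted geometrically as in [KS]. The divisor in Section 6.1 is a version of one used in [BCMP3].

## 2. Statement of results

The diagonal torus $T$ acts on $\mathbb C^n$ with characters $y_1,\dots,y_n$, and $F_i$ is the span of the first $i$ coordinate vectors. Our strings and puzzles are mirror images of those in [Bu].

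### 2.1. Puzzles

Let $Q$ be the quiver
$$U\to1\to2\to3\to W,\qquad 4\to2,$$
with simple roots $\alpha_i$. The vertices $1,2,3,4$, and the roots supported on them, are called *inner*. Bold strings denote sums, so $\mathbf{12234}=\alpha_1+2\alpha_2+\alpha_3+\alpha_4$.

An edge with label $\ell\in\{0,\dots,7\}$ carries the root $L_\ell$ if it is parallel to the left side of the puzzle, $R_\ell$ if it is parallel to the right side, and $H_\ell$ if it is horizontal.

| $\ell$ | $L_\ell-\alpha_W$ | $R_\ell-\alpha_U$ | $H_\ell-\alpha_U-\alpha_W$ | pairs $lr$ with $L_l+R_r=H_\ell$ |
|---|---|---|---|---|
| 0 | **1234** | zero | **1234** | 00, 13, 25, 47 |
| 1 | **234** | **12** | **12234** | 11, 24, 30, 67 |
| 2 | zero | **123** | **123** | 22, 41, 50, 63 |
| 3 | **12234** | **1** | **112234** | 01, 26, 33, 57 |
| 4 | **3** | **12234** | **122334** | 12, 70, 44, 65 |
| 5 | **123** | **1234** | **1122334** | 02, 46, 55, 73 |
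| 6 | **23** | **112234** | **11222334** | 32, 54, 71, 66 |
| 7 | **122334** | **124** | **112223344** | 04, 16, 35, 77 |

These 24 roots and the 12 inner positive roots are all the positive roots of $E_6$. The pairs in the last column are the *triangles with base* $\ell$.

Fourteen triangles have *legs*, which are grouped into triples with sum zero:

| | legs | | legs |
|---|---|---|---|
| 67 | $-\mathbf{2},-\mathbf{4},\mathbf{24}$ | 46 | $-\mathbf{3},-\mathbf{124},\mathbf{1234}$ |
| 57 | $-\mathbf{12},-\mathbf{4},\mathbf{124}$ | 73 | $\mathbf{1},\mathbf{23},-\mathbf{123}$ |
| 33 | $\mathbf{1},\mathbf{2},-\mathbf{12}$ | 71 | $\mathbf{3},\mathbf{12},-\mathbf{123}$ |
| 65 | $-\mathbf{23},-\mathbf{4},\mathbf{234}$ | 54 | $-\mathbf{123},-\mathbf{24},\mathbf{12234}$ |
| 44 | $-\mathbf{3},-\mathbf{24},\mathbf{234}$ | 35 | $\mathbf{2},\mathbf{1234},-\mathbf{12234}$ |
| 55 | $-\mathbf{123},-\mathbf{4},\mathbf{1234}$ | 16 | $-\mathbf{234},-\mathbf{1},\mathbf{1234}$ |
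| 66 | $-\mathbf{1},-\mathbf{2},\mathbf{12};\ -\mathbf{23},-\mathbf{124},\mathbf{12234}$ | 77 | $\mathbf{3},\mathbf{24},-\mathbf{234};\ \mathbf{23},\mathbf{124},-\mathbf{12234}$ |

Let $\rho(lr)\in\{0,1,2\}$ be the number of triples. The triangles with $\rho=0$ are Buch's triangular pieces.

A *slope* is a rational linear form $\theta=(k_1,k_2,k_3,k_4)$, where $k_i=\theta(\alpha_i)$, that vanishes on no inner root. Define:

- $\mathrm{up}(lr)=(-1)^{\rho(lr)}$ if $\theta$ is positive on exactly one leg of each triple, and $0$ otherwise;
- $\mathrm{down}(lr)=(-1)^{\rho(lr)}$ if $\theta$ is positive on exactly two legs of each triple, and $0$ otherwise.

Both are $1$ when $\rho=0$.

Cut an upright triangle of side $n$ into $n$ bottom triangles and $\binom n2$ vertical rhombi. A rhombus has position $(i,j)$, with $i<j$, if moving southwest and southeast from it leads to bottom edges $i$ and $j$. For this rhombus put $z=y_i/y_j$.

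A *puzzle* is a labeling of the edges of these pieces subject to the following rules.

- A bottom triangle has left and right labels $l,r$, and its bottom label is the base of the triangle $lr$. Its weight is $\mathrm{up}(lr)$.
- A rhombus has labels $l,r,r',l'$ on its NW, NE, SW, SE sides, and is of one of two kinds.
  - It is *equivariant*: $lr=l'r'\in\{10,20,21,23,27,40,43,60\}$. Its weight is $1-z$.
  - The pairs $lr$ and $l'r'$ are triangles with the same base. Its weight is $\mathrm{up}(lr)\,\mathrm{down}(l'r')$, multiplied by $z$ if $\theta(L_{l'}-L_l)<0$.

The weight $\mathrm{wt}_\theta(P)$ is the product of the weights of the pieces. It depends only on the signs of $\theta$ on inner roots. All three boundary strings are read from left to right.

### 2.2. Two-step flag varieties

Let $Y=\mathrm{Fl}(a,b;n)=\{A\subset B\}$. For a string $u$ with $a$ zeros, $b-a$ ones and $n-b$ twos, let $Y^u$ be the closure of the cell
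$$\dim A\cap F_i=\#\{j\le i:u_j=0\},\qquad \dim B\cap F_i=\#\{j\le i:u_j\le1\}.$$
Its codimension is $|u|=\#\{i<j:u_i<u_j\}$.

Let $D_A,D_B$ be the divisors on $Y^u$ of the Plücker coordinates $p_{\{j:u_j=0\}}(A)$ and $p_{\{j:u_j\le1\}}(B)$. For $s\in\mathbb Q^2$ define
$$\mathcal O^u_s=\pi_*\big[\mathcal O(\lfloor\epsilon\,\pi^*(s_1D_A+s_2D_B)\rfloor)\big]\in K_T(Y),$$
where $\pi$ is an equivariant log resolution and $\epsilon>0$ is small. By Lemma 5.2 this is independent of $\pi$.

For each $s$ these classes form a basis, by triangularity. If $s_1,s_2>0$, then $\mathcal O^u_s=[\mathcal O_{Y^u}]$.

**Theorem A.** Let $\theta$ be a slope, and put $s=(-k_1,-k_2-k_3-k_4)$ and $t=(k_1+k_2,k_3)$. Then
$$\mathcal O^u_s\cdot\mathcal O^v_t=\sum_P\mathrm{wt}_\theta(P)\,\mathcal O^{w(P)}_{s+t},$$
where $P$ runs over puzzles with left side $u$ and right side $v$, and $w(P)$ is the bottom side.

Every generic pair $(s,t)$ arises in this way. The slope $(-1,2,1,-10)$ gives structure sheaves throughout. For every slope, the lowest-order part of the formula is Buch's theorem.

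### 2.3. Quantum K-theory

Assign *heights* to the vertices of a puzzle. The left corner has height $0$, and moving rightwards along an edge with root $x=\sum x_i\alpha_i$ adds $\eta(x)=x_2-x_3$. Thus $\eta=-1$ on $L_4$, $\eta=1$ on $L_3,R_1,R_4,R_6,R_7,H_1,H_3,H_6,H_7$, and $\eta=0$ on the other edges.

An edge, bottom triangle or half-rhombus is *high* if all its vertices have height at least $0$, and *low* otherwise. According to its type, it uses the slope
$$\theta^{\rm hi}=(10,-1,2,-100)\qquad\text{or}\qquad\theta^{\rm lo}=(10,2,-1,-100).$$
The factor $z$ of a rhombus uses the slope of its upper half. Call the resulting weight $\mathrm{qwt}(P)$.

Explicitly, the triangles with $\rho>0$ and nonzero weight are listed below. The factor $z$ occurs when $l'$ precedes $l$ in the stated order.

| type | up | down | order |
|---|---|---|---|
| high | 16, 54, 55, 57, 65, 33, 35, 44, 46 | 73, 67, 71, 77 | 1, 3, 0, 7, 2, 6, 4, 5 |
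| low | 16, 54, 55, 57, 65, 66, 67, 71 | 73, 33, 35, 44, 46 | 1, 0, 7, 3, 4, 2, 6, 5 |

Let $X=\mathrm{Gr}(m,n)=\mathrm{Fl}(m,m;n)$, with $0<m<n$. Its Schubert classes $\mathcal O^\lambda=[\mathcal O_{X^\lambda}]$ are indexed by strings of $m$ zeros and $n-m$ twos. In $QK_T(X)$ write
$$\mathcal O^\lambda\star\mathcal O^\mu=\sum_{\nu,d}N^{\nu,d}_{\lambda,\mu}\,q^d\,\mathcal O^\nu.$$
For $0\le d\le\min(m,n-m)$ define three strings:

- $u$ is $\lambda$ with its first $d$ zeros replaced by 4 and its last $d$ twos replaced by 3;
- $v$ is $\mu$ with its last $d$ twos replaced by 1;
- $w$ is $\nu$ with its last $d$ zeros replaced by 1.

**Theorem B.** The constant $N^{\nu,d}_{\lambda,\mu}$ vanishes unless $d\le\min(m,n-m)$ and every 4 in $u$ precedes every 3. When these conditions hold,
$$N^{\nu,d}_{\lambda,\mu}=\sum_P\mathrm{qwt}(P),$$
summed over puzzles with left, right and bottom sides $u,v,w$.

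**Corollary C.** Every summand in Theorem B, multiplied by $(-1)^{|\lambda|+|\mu|-|\nu|-nd}$, lies in
$$\mathbb Z_{\ge0}[\,y_1/y_2-1,\ \dots,\ y_{n-1}/y_n-1\,].$$
Hence so does $(-1)^{|\lambda|+|\mu|-|\nu|-nd}N^{\nu,d}_{\lambda,\mu}$.

**Examples.** For $\mathbb P^2$, take $\lambda=\mu=022$ and $d=1$, so $u=423$ and $v=021$. The bottoms $212$ and $221$ receive weights $y_1/y_2$ and $(1-y_1/y_2)\,y_1/y_3$.

For $\mathrm{Gr}(2,4)$, take $\lambda=\mu=0202$, $d=1$ and all $y_i=1$. The bottoms $2012$, $0221$, $0212$ receive weights $1,1,-1$. In partition notation this is the known product $\mathcal O^{(2,1)}\star\mathcal O^{(2,1)}=q(\mathcal O^{(2)}+\mathcal O^{(1,1)}-\mathcal O^{(2,1)})$.

## 3. Root vectors

Let $\langle x,y\rangle=\sum_i x_iy_i-\sum_{i\to j}x_iy_j$ be the Euler form on dimension vectors. Let $M_x$ be the indecomposable representation attached to a positive root $x$.

Since $M_x$ is rigid, $\langle N,M_x/N\rangle\ge0$ for every subrepresentation $N$. If $x=x'+x''$ is a sum of positive roots, then $\langle x',x''\rangle+\langle x'',x'\rangle=-1$. Order the summands so that $\langle x',x''\rangle\ge0$, and let $\mathrm{Sp}(x)$ be the set of first summands obtained in this way. As in any simply laced root system, $|\mathrm{Sp}(x)|=\mathrm{ht}(x)-1$.

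Hom and Ext between two indecomposables are never both nonzero, so $\mathrm{Ext}^1(M_{x'},M_{x''})=0$. By Schofield's criterion [Sc], $M_x$ then has a subrepresentation of dimension $x'$. It has none of dimension $x''$.

Let $\mathcal H$ be the generic Hall algebra of $Q$ over $\mathbb Z[\tau]$. The coefficient of $[M]$ in $[N]*[N']$ counts, over $\mathbb F_\tau$, the subrepresentations of $M$ isomorphic to $N$ with quotient $N'$. Let $e_i$ be the simple classes. We use two standard facts.

- The algebra $\mathcal H$ is generated by the divided powers of the $e_i$ [Re].
- Put $\tau=\kappa^2$ and $F\circ G=\kappa^{\langle\deg G,\deg F\rangle}F*G$. Then $(\mathcal H\otimes\mathbb Q(\kappa),\circ)$ is the positive part of the quantum group [Ri].

In this section $\theta$ is a linear form on the whole root lattice. Write $\mathrm{pos}(x)$ for the number of elements of $\mathrm{Sp}(x)$ on which $\theta$ is positive.

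**Proposition 3.1.** Suppose $\theta(x)=0$ and $\theta$ is nonzero on $\mathrm{Sp}(x)$. There are elements $E_x\in\mathcal H$ of degree $x$, depending only on the signs of $\theta$ on $\mathrm{Sp}(x)$, with $E_{\alpha_i}=e_i$ and the following properties.

Let $x,y$ be distinct positive roots with $\rho=\langle x,y\rangle\ge0$. Suppose the positive roots killed by $\theta$ are exactly $x$, $y$, and $x+y$ if this is a root.

(a) If $x+y$ is not a root, then $E_x*E_y=\tau^\rho E_y*E_x$.

(b) If $x+y$ is a root, let $E^\pm_{x+y}$ correspond to small perturbations of $\theta$ with $\pm\theta(x)>0$. Put $\sigma=\mathrm{pos}(x)+\mathrm{pos}(y)-\mathrm{pos}(x+y)$. Then $|\sigma|\le\rho$, $\sigma\equiv\rho\pmod 2$, and
$$cE^+_{x+y}=E_x*E_y-\tau^{\rho+1}E_y*E_x,\qquad cE^-_{x+y}=E_x*E_y-\tau^{\rho}E_y*E_x,$$
where $c=(-1)^\rho\tau^{(\rho+\sigma)/2}$.

*Proof. Construction.* We use Lusztig's braid group action [Ja, Chapter 8]. For adjacent vertices it satisfies
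$$T_i(e_j)=e_i\circ e_j-\kappa^{-1}e_j\circ e_i,\qquad T_iT_j(e_i)=e_j.$$
For distinct nonadjacent vertices, $T_i(e_j)=e_j$.

A generic $\theta\in x^\perp$ lies on the wall between two Weyl chambers indexed by $\omega$ and $\omega s_i$, where $\omega\alpha_i=x$. Put $\tilde E_x=T_\omega(e_i)$.

The chambers around a face of codimension two form a coset $\omega\langle s_i,s_j\rangle$. Take $\omega$ minimal, put $x=\omega\alpha_i$ and $y=\omega\alpha_j$, and apply $T_\omega$ to the identities above. This shows that $\tilde E_x$ and $\tilde E_y$ do not change across the face. If $x+y$ is not a root, they commute for $\circ$, which gives (a). Otherwise
$$\begin{aligned}\tilde E^-_{x+y}&=\kappa^{-1-\rho}\,(\tilde E_x*\tilde E_y-\tau^\rho\tilde E_y*\tilde E_x),\\ \tilde E^+_{x+y}&=-\kappa^{-2-\rho}\,(\tilde E_x*\tilde E_y-\tau^{\rho+1}\tilde E_y*\tilde E_x).\end{aligned}\tag{1}$$
Sign regions are convex, so each $\tilde E_x$ depends only on the signs on $\mathrm{Sp}(x)$.

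*Normalization.* We claim that the coefficient of $[M_x]$ in $\tilde E_x$ is
$$\kappa^{1-\mathrm{ht}(x)}(-\kappa)^{-\mathrm{pos}(x)}.\tag{2}$$
In (1), the product $\tilde E_y*\tilde E_x$ does not involve $[M_{x+y}]$. Crossing a wall from the negative to the positive side therefore multiplies the coefficient by $-\kappa^{-1}$. So it suffices to prove (2) for one $\theta$.

We induct on the height of $x$. Consider the open cone of $\theta\in x^\perp$ for which $M_x$ is stable, meaning that $\theta$ is negative on all proper nonzero subrepresentations. It contains $\langle x,\cdot\rangle-\langle\cdot,x\rangle$, and $\mathrm{pos}(x)=0$ on it.

At a generic point of a facet of this cone, $M_x$ is strictly semistable and the roots killed by $\theta$ form a system of rank two. Hence there is a sequence $0\to M_{x'}\to M_x\to M_{x''}\to0$ with stable ends. There are no nonzero maps between the ends, so $\langle x',x''\rangle=0$ and the subrepresentation of dimension $x'$ is unique. The first line of (1) and induction now give (2).

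Let $E_x$ be $\tilde E_x$ divided by (2). Then (1) becomes the pair of formulas in (b), with $c=\kappa^\rho(-\kappa)^\sigma$.

*Integrality.* We induct on height again. If $E_x,E_y\in\mathcal H$, then $c$ lies in $\mathbb Z[\tau]$, being the coefficient of $[M_{x+y}]$ in $E_x*E_y$. Thus $\sigma\equiv\rho\pmod2$ and $\sigma\ge-\rho$. Replacing $\theta$ by $-\theta$ negates $\sigma$, so also $\sigma\le\rho$. Therefore
$$E^+_{x+y}-E^-_{x+y}=(1-\tau)\,\tau^\rho c^{-1}\,E_y*E_x\tag{3}$$
lies in $\mathcal H$. On the stable cone, the root vector is a commutator of lower root vectors, so it lies in $\mathcal H$. By (3) it does so for every $\theta$. ∎

## 4. The local identities

### 4.1. Passing to Laurent polynomials

Let $\mathcal S_x$ be the space of Laurent polynomials over the local ring $\mathbb Q[\tau]_{(\tau)}$ in variables $\xi_{i,1},\dots,\xi_{i,x_i}$, symmetric for each vertex $i$. The associative shuffle product on $\mathcal S=\bigoplus\mathcal S_x$ is
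$$F*G=\sum F(\xi')G(\xi'')\prod_{i\to j}\Big(1-\frac{\xi'_i}{\xi''_j}\Big)\Big(1-\tau\frac{\xi''_i}{\xi'_j}\Big)\prod_i\frac{1-\tau\xi'_i/\xi''_i}{1-\xi'_i/\xi''_i}.\tag{4}$$
The sum runs over all ways to split the variables into $\xi'$ and $\xi''$. Each factor stands for the product over all pairs of variables of the indicated kinds.

Sending $e_i$ to $1\in\mathcal S_{\alpha_i}$ defines a homomorphism $\phi:\mathcal H\to\mathcal S$. Indeed, for $i\to j$ the Serre element $e_j*e_i*e_i-(1+\tau)e_i*e_j*e_i+\tau e_i*e_i*e_j$ maps to the symmetrization of
$$(1-\tau)\frac{(X_1-\tau X_2)(X_2-\tau X_1)}{X_2-X_1},\qquad X_k=\xi_{i,k}/\xi_j,$$
which is zero. The other Serre relation gives the same expression with indices exchanged. Divided powers cause no poles, since $\tau$-factorials equal $1$ at $\tau=0$.

Call a root *thin* if its coefficients are at most 1. For a thin root $x$, each arrow $i\to j$ of its support determines an element $x'\in\mathrm{Sp}(x)$, namely the part on the side of $j$. Then
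$$\phi(E_x)=(1-\tau)^{\mathrm{ht}(x)-1}\prod_{i\to j\,:\ \theta(x')<0}\xi_i/\xi_j.\tag{5}$$
To see this, move $\theta$ to a facet of its sign region and apply Proposition 3.1(b), in which $\rho=0$ and $c=1$. The formula follows by induction from
$$(1-\tau X)-\tau(1-X)=1-\tau,\qquad(1-\tau X)-(1-X)=(1-\tau)X.$$

### 4.2. One slope

Fix a slope $\theta$, generic within its chamber. From the first table of Section 2, the numbers $\langle L_l,R_r\rangle$ for $r=0,\dots,7$ are:

| $l$ | values | $l$ | values |
|---|---|---|---|
| 0 | 0 0 0 1 0 1 1 1 | 4 | 0 0 1 0 1 1 1 0 |
| 1 | 0 0 0 0 1 1 1 1 | 5 | 0 1 1 1 1 1 2 1 |
| 2 | 0 0 0 0 0 0 0 0 | 6 | 0 1 1 0 2 1 2 1 |
| 3 | 0 1 0 1 1 1 2 2 | 7 | 0 1 1 1 2 2 3 2 |

The value on a triangle is $\rho(lr)$. The remaining zeros are exactly the equivariant pairs.

Each decomposition of $L_l$ or $R_r$ into two positive roots involves an inner root. So $\theta$ determines $E_{L_l}$ and $E_{R_r}$. Let $\mathsf L_l,\mathsf R_r$ be their images under $\phi$ at $\tau=0$.

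For a base $h$, order the left labels of its four triangles by declaring $l'<l$ when $\theta(L_{l'}-L_l)<0$. Given an initial segment $I$, extend $\theta$ so that $\theta(H_h)=0$ and, among these four labels, $\theta(L_l)<0$ exactly for $l\in I$. Let $E_h(I)$ be the resulting root vector, and let $\mathsf H_h(I)$ be its image under $\phi$ at $\tau=0$. Put $\mathsf H_h=\mathsf H_h(\varnothing)$ and $z=\xi_U/\xi_W$.

**Lemma 4.1.** $\phi(E_h(\mathrm{all}))=z\,\phi(E_h(\varnothing))$.

*Proof.* For $h=2$ this is (5). Every other $H_h$ has decompositions involving an inner root. Move $\theta$ to a generic point of a facet of the region cut out by their signs. There $\theta(\beta)=0$ for an inner root $\beta$ with $H_h=H_{h'}+\beta$.

Proposition 3.1(b) expresses $E_h(I)$ through $E_{h'}(I)$ and $E_\beta$, for $I=\varnothing$ and $I=\mathrm{all}$. The coefficients agree in the two cases, because $\mathrm{pos}(H_h)$ and $\mathrm{pos}(H_{h'})$ both change by 4. Induct on height. ∎

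**Proposition 4.2.** For all $l,r$,
$$(1-z)\,\mathsf L_l*\mathsf R_r=\sum_{l',r'}\mathrm{wt}(l,r,r',l')\ \mathsf R_{r'}*\mathsf L_{l'},\tag{6}$$
where the sum is over the allowed rhombi. Moreover, modulo products of the form $\mathsf R*\mathsf L$,
$$\mathsf L_l*\mathsf R_r\equiv\begin{cases}\mathrm{up}(lr)\,\mathsf H_h&\text{if $lr$ is a triangle with base }h,\\0&\text{otherwise.}\end{cases}\tag{7}$$

*Proof.* Extend $\theta$ by $\theta(L_l)=\theta(R_r)=0$. If $lr$ is not a triangle, both statements follow from Proposition 3.1(a).

For a triangle we must compute $\sigma$. If $\rho=0$, then $\sigma=0$. For the other cases, consider the inner roots $\beta$ such that $x-\beta$ is a root. The table lists $\beta$ if $\beta\in\mathrm{Sp}(x)$, that is, if $\langle\beta,x\rangle\ge1$, and lists $-\beta$ otherwise. All entries are roots, written without bold type.

| $\ell$ | $x=L_\ell$ | $x=R_\ell$ | $x=H_\ell$ |
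|---|---|---|---|
| 0 | −1, −4, −124, −1234 | none | −4 |
| 1 | −4, −24, −234 | 2, 12 | 2, −24 |
| 2 | none | 3, 23, 123 | none |
| 3 | 2, −12, −24, −124, −12234 | 1 | −1, 12, −124 |
| 4 | −3 | 2, 23, −24, 234, 12234 | 3, 23, −234 |
| 5 | −1, −12, −123 | 3, −4, 234, 1234 | −1, 3, 123, −1234 |
| 6 | −2, −23 | −1, 12, 123, −124, 1234, 12234 | 2, −12, 23, 123, −12234 |
| 7 | 3, 23, −123, −234, −1234, −12234 | −4, 24, 124 | −4, −24, −124, 234, −1234, 12234 |

Form one list from the entries for $L_l$ and $R_r$. Form a second from the entries for $H_h$ and the three differences $L_{l'}-L_l$ given by the other triangles with base $h$. Then $\sigma$ is the number of $\theta$-positive entries in the first list minus the number in the second.

In each of the fourteen cases, cancelling common entries leaves the legs in the first list and their negatives in the second. For example, for 67 the lists are $(-2,-23,-4,24,124)$ and $(2,-24,4,-23,124)$. Hence $\sigma$ is the sum of the signs of $\theta$ on the legs.

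At $\tau=0$, therefore, $c$ becomes $\mathrm{up}(lr)$ and $\tau^\rho/c$ becomes $\mathrm{down}(lr)$. With $I=\{l':l'<l\}$, Proposition 3.1(b) and (3) give
$$\mathsf L_l*\mathsf R_r=\mathrm{up}(lr)\,\mathsf H_h(I),\qquad \mathsf H_h(I)-\mathsf H_h(I\cup\{l\})=\mathrm{down}(lr)\,\mathsf R_r*\mathsf L_l.\tag{8}$$
This proves (7). By Lemma 4.1,
$$(1-z)\mathsf H_h(I)=\big(\mathsf H_h(I)-\mathsf H_h(\mathrm{all})\big)+z\big(\mathsf H_h(\varnothing)-\mathsf H_h(I)\big).\tag{9}$$
Telescoping both differences with (8) proves (6). ∎

We record three cases of (4) at $\tau=0$. In each, the factor other than $e_2$ has a thin degree containing all four inner vertices:
$$e_2*1=1,\qquad e_2*\xi_2^{-1}=\xi_3^{-1},\qquad 1*e_2=1-\frac{\xi_1\xi_4}{\xi_{2,1}\xi_{2,2}}.\tag{10}$$

### 4.3. Two slopes

**Proposition 4.3.** Fix the height $p$ of the left vertex, and give each edge the polynomial determined by its own type, high or low. Then (6) and (7) hold with the quantum weights.

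*Proof.* On the segment from $\theta^{\rm lo}$ to $\theta^{\rm hi}$, only two inner positive roots change sign: first $\alpha_3$, then $\alpha_2$. Among the $\mathsf L$ and $\mathsf R$, only $\mathsf L_3,\mathsf L_4,\mathsf L_6,\mathsf L_7$ and $\mathsf R_1,\mathsf R_2,\mathsf R_4,\mathsf R_5$ depend on the type.

*The upper edges.* Since $\eta(R_r)\ge0$, the two upper edges have the same type unless $l=3$ and $p=-1$. For that case we claim
$$\mathsf L_3^{\rm lo}*\mathsf R_r^{\rm hi}=\mathsf L_3^{\rm lo}*\mathsf R_r^{\rm lo}.$$
By (3), for $r=2,5,1,4$ the difference $\mathsf R_r^{\rm hi}-\mathsf R_r^{\rm lo}$ is, up to sign, respectively
$$\mathsf R_1^{\rm lo}*e_3,\qquad\mathsf R_7*e_3,\qquad\mathsf R_3*e_2,\qquad\mathsf R_5^{\rm hi}*e_2.$$
Now $\mathsf L_3^{\rm lo}*\mathsf R_k^{\rm lo}=0$ for $k=1,7$ by Proposition 3.1(a), and for $k=3,5$ by (8). This proves the claim, the case $r=4$ using the case $r=5$. So we may always compute $\mathsf L_l*\mathsf R_r$ with the slope of the upper half.

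*Pairs that are not triangles.* The product vanishes unless the pair is equivariant. The type-dependent factors in equivariant pairs are $\mathsf R_1$ in 21, $\mathsf L_4$ in 40 and 43, and $\mathsf L_6$ in 60. In each case the other edge has $\eta=0$, so the factor has the same type on opposite sides of the rhombus.

*Triangles with $\eta(H_h)=0$.* Everything has one type unless $l=4$ and $p=0$. Then the upper half is low, while the base and lower half are high.

For 44 and 46 the low up-weight is zero, so both sides vanish. For 41 and 47, the bases $H_2,H_0$ have no decomposition involving $\alpha_2$ or $\alpha_3$. The set $I$ in (8), computed with $\theta^{\rm lo}$, is $\varnothing$ or $\{0,1\}$ respectively. It is also an initial segment for $\theta^{\rm hi}$, so we may telescope (9) using $\theta^{\rm hi}$. This gives the stated weights.

*Triangles with $\eta(H_h)=1$.* Everything has one type unless $p=-1$. Then both halves, the base and the SW edge are low. The SE edge is high exactly when $l'\ne3$, and this matters only for $l'r'\in\{67,66,71,77\}$. All four have low down-weight zero. The identities for $\theta^{\rm lo}$ are therefore the required ones. ∎

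## 5. Two-step flag varieties

### 5.1. The geometric meaning of a product

From now on $\tau=0$. In (4) we sum only over splittings of the inner variables and omit the denominators at $U$ and $W$. The variables at $U$ and $W$ are assigned to the factors in their natural order. This product is associative and linear over those variables. It agrees with (4) in the degrees used in Section 4.

Let $\mathrm{Rep}_x$ be the space of complex representations of dimension $x$. Write $V_i$ for the space at an inner vertex, and $G_x=\prod GL(V_i)$. A Laurent polynomial of degree $x$ is an equivariant K-class on $\mathrm{Rep}_x$.

For $x=x^{(1)}+\dots+x^{(k)}$, let $\widetilde{\mathrm{Rep}}$ parametrize representations with a filtration whose subquotients have these dimensions, listed from the bottom, and which induces the coordinate flags on $U$ and $W$. It is a vector bundle over a flag variety. So it is smooth and irreducible, and its map to $\prod_j[\mathrm{Rep}_{x^{(j)}}/G_{x^{(j)}}]$ is smooth.

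By the Koszul resolution and localization on the flag variety, a $k$-fold shuffle product is the pushforward along $\widetilde{\mathrm{Rep}}\to\mathrm{Rep}_x$ of the product of the factors, evaluated on the subquotients.

Take $\gamma=aH_0+(b-a)H_1+(n-b)H_2$ and $U=W=\mathbb C^n$. Let $\mathrm{Rep}^\circ\subset\mathrm{Rep}_\gamma$ be the open set where the composite $g:U\to W$ is invertible, $V_4\to W$ is injective, and $V_1\oplus V_4\to V_2$ is surjective.

The group $G_\gamma$ acts freely on it, with quotient $GL_n\times Y$. The representation at $(g,A,B)$ is
$$\mathbb C^n\xrightarrow{g}\mathbb C^n\hookrightarrow\mathbb C^n\oplus B/A\twoheadrightarrow\mathbb C^n=\mathbb C^n,\tag{11}$$
with $V_4=B$ mapped diagonally. Restriction to $g=1$ defines a map $\mathrm{ev}$ to $K_T(Y)\otimes\mathbb Q$, sending $\xi_{U,i}$ and $\xi_{W,i}$ to $y_i$.

For a string $u$ write $\mathsf L_u=\mathsf L_{u_1}*\dots*\mathsf L_{u_n}$, and similarly $\mathsf R_v$ and $\mathsf H_w$.

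If $\sum H_{w_i}=\gamma$, comparing the coefficients of $\alpha_1$ and $\alpha_3$ shows that all $w_i\le2$. Hence $w$ indexes a Schubert variety of $Y$. A filtration of (11) of this type forces $gF_i=F_i$ for all $i$. It is then given by flags
$$B_i\subset F_i\cap A^i,\qquad A\subset A^i\subset B,$$
with $\dim B_i=\#\{j\le i:w_j\le1\}$ and $\dim A^i/A=\#\{j\le i:w_j=1\}$. Its terms at vertices 2 and 4 are $F_i\oplus A^i/A$ and $B_i$.

Let $Z_w$ be the variety of these data. It is a resolution of $Y^w$. Let $\Phi_w$ be the pushforward of $\prod_i\mathsf H_{w_i}$ from $Z_w$ to $Y$.

**Proposition 5.1.** Let $u,v\in\{0,\dots,7\}^n$ satisfy $\sum L_{u_i}+\sum R_{v_i}=\gamma$. Then
$$\mathrm{ev}(\mathsf L_u*\mathsf R_v)=\sum_P\mathrm{wt}(P)\,\Phi_{w(P)},$$
summed over puzzles with left side $u$ and right side $v$. This holds for a single slope and for the two-slope weights.

*Proof.* Put $\Pi=\prod_{i<j}(1-y_i/y_j)$. Apply (6) at every rhombus, from the top down, and then (7) at every bottom triangle.

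The terms suppressed in (7) require a subrepresentation with $\dim U>\dim W$. Since $g$ is invertible, they vanish under $\mathrm{ev}$. Hence
$$\Pi\cdot\mathrm{ev}(\mathsf L_u*\mathsf R_v)=\sum_P\mathrm{wt}(P)\,\mathrm{ev}(\mathsf H_{w(P)}).$$
Over $GL_n\times Y$, the filtration variety for $w$ is the product of the upper triangular group with $Z_w$. The class of that subgroup restricts to $\Pi$ at $g=1$, so $\mathrm{ev}(\mathsf H_w)=\Pi\,\Phi_w$. We may cancel $\Pi$ because $K_T(Y)$ is free over $K_T(\mathrm{pt})$. ∎

### 5.2. Birational invariance

**Lemma 5.2.** Let $D$ be a $T$-stable $\mathbb Q$-divisor on a smooth variety $Z$, with $(Z,D-\lfloor D\rfloor)$ klt. For every equivariant log resolution $\pi:Z'\to Z$,
$$\pi_*[\mathcal O(\lfloor\pi^*D\rfloor)]=[\mathcal O(\lfloor D\rfloor)].$$

*Proof.* By the projection formula we may assume $\lfloor D\rfloor=0$. Local vanishing [La, Theorem 9.4.1] and the klt condition give $R\pi_*\mathcal O(K_{Z'/Z}-\lfloor\pi^*D\rfloor)=\mathcal O_Z$. Apply Grothendieck duality. ∎

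### 5.3. Proof of Theorem A

The representation (11) has exactly one subrepresentation of dimension $\sum L_{u_i}$. At $g=1$, it and its quotient are
$$0\to A\to B=B\to\mathbb C^n\quad(V_4=B),$$
$$\mathbb C^n\to\mathbb C^n/A=\mathbb C^n/A\to\mathbb C^n/B\to0\quad(V_4=0).$$
Each identifies $Y$ with an open part of the corresponding quotient stack.

Thus $\mathrm{ev}(\mathsf L_u*\mathsf R_v)$ is a product of two classes. The first is pushed forward from the resolution $\{A_i\subset B_i\subset F_i\}$ of $Y^u$. The second is pushed forward from the dual resolution of $Y^v$.

On these two resolutions and on $Z_w$, the subquotients define the divisors in the following table. They have simple normal crossings, by the smoothness noted in Section 5.1.

| subquotient | equation | multiplicity in $(D_A,D_B)$ | coefficient |
|---|---|---|---|
| $L_0$ | $V_1\to V_2$ | $(1,0)$ | $-k_1$ |
| $L_0$ | $V_3\to W$ | $(1,1)$ | $-\theta(\mathbf{1234})$ |
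| $L_1$ | $V_3\to W$ | $(0,1)$ | $-\theta(\mathbf{234})$ |
| $R_1$ | $U\to V_1$ | $(1,0)$ | $\theta(\mathbf{12})$ |
| $R_2$ | $U\to V_1$ | $(1,1)$ | $\theta(\mathbf{123})$ |
| $R_2$ | $V_2\to V_3$ | $(0,1)$ | $k_3$ |
| $H_0$ | $V_4\to V_2$ | $(1,1)$ | $-k_4$ |
| $H_1$ | $\det(V_1\oplus V_4\to V_2)$ | $(1,0)$ | $k_2$ |
| $H_1$ | $V_4\to V_3$ | $(0,1)$ | $-\theta(\mathbf{24})$ |

To verify the multiplicities, multiply the equations with these exponents. Up to a character, the result is a section of $\det A^{-1}$ or $\det B^{-1}$. It does not vanish on the Schubert cell, which is an affine space. So it is proportional to the Plücker coordinate.

The last column is the coefficient in the combination of $D_A,D_B$ given by $s$, $t$ or $s+t$, respectively.

We claim that the product of the factors on each resolution is $\mathcal O(-\Delta)$, where $\Delta$ is the sum of the divisors with negative coefficient. For thin roots this is (5), since the unlisted arrows are invertible.

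For $H_1$, move $k_2$ to zero while keeping $\theta(\mathbf{24})$ fixed. Proposition 3.1 gives
$$\mathsf H_1=e_2*f\quad(k_2>0),\qquad\mathsf H_1=e_2*f-f*e_2\quad(k_2<0).$$
Here $f$ has degree $H_0$, and equals $1$ if $\theta(\mathbf{24})<0$ and $\xi_4/\xi_2$ otherwise. Where $U\to W$ is invertible, the subrepresentation occurring in $f*e_2$ has $V_2\cong V_3$. The claim therefore follows from (10).

The three classes are thus $\mathcal O^u_s$, $\mathcal O^v_t$ and $\Phi_w=\mathcal O^w_{s+t}$. Proposition 5.1 finishes the proof. ∎

## 6. Proof of Theorem B

### 6.1. The quantum product as one pushforward

For $d\le\min(m,n-m)$, let
$$\mathcal M_d=\{A\subset S_1,S_2,B\subset C\subset\mathbb C^n\},$$
where $\dim A=m-d$, $\dim C=m+d$, and $S_1,S_2,B$ have dimension $m$. This is a smooth variety of dimension $\dim X+nd$. Let $\mathrm{pr}_1,\mathrm{pr}_2,\mathrm{pr}_3$ be its projections to $X$, and put
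$$(\zeta_1\odot\zeta_2)_d=\mathrm{pr}_{3*}(\mathrm{pr}_1^*\zeta_1\cdot\mathrm{pr}_2^*\zeta_2).$$
We use three known results, all valid equivariantly.

1. The class $(\zeta_1\odot\zeta_2)_d$ equals the corresponding pushforward from $\overline{\mathcal M}_{0,3}(X,d)$ [BM, Theorem 4.2].
2. The coefficient of $q^d$ in $\zeta_1\star\zeta_2$ is $(\zeta_1\odot\zeta_2)_d-\psi((\zeta_1\odot\zeta_2)_{d-1})$, where $\psi(\zeta)=(\zeta\odot1)_1$ [BCMP2, Proposition 3.2]. The second term is absent for $d=0$.
3. No power $q^d$ with $d>\min(m,n-m)$ occurs [BCMP1].

Let $D_{12}\subset\mathcal M_d$ be the divisor of $\det(S_1/A\to C/S_2)$. Define $D_{13}$ in the same way, using $B$ in place of $S_2$. These divisors are locally generic determinantal hypersurfaces. They have rational singularities and log canonical threshold 1. We claim that
$$(\mathcal O^\lambda\star\mathcal O^\mu)_d=\mathrm{pr}_{3*}\big(\mathrm{pr}_1^*\mathcal O^\lambda\cdot\mathrm{pr}_2^*\mathcal O^\mu\cdot[\mathcal O(-D_{12})]\big).\tag{12}$$

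This is clear for $d=0$. For $d\ge1$, the subtracted term in fact 2 is a pushforward from the smooth irreducible variety of
$$(A'\subset S_1,S_2,S\subset C')\in\mathcal M_{d-1},\qquad A''\subset S,B\subset C'',$$
where $\dim A''=m-1$ and $\dim C''=m+1$.

This variety is birational to $D_{12}$ over $X^3$. In one direction, put $A=A'\cap B$ and $C=C'+B$. In the other, put
$$A'=S_1\cap S_2,\quad C'=S_1+S_2,\quad S=A'+(B\cap C'),\quad A''=S\cap B,\quad C''=S+B.$$
Both varieties have rational singularities, so their structure sheaves have the same pushforward to $X^3$. Since $[\mathcal O(-D_{12})]=1-[\mathcal O_{D_{12}}]$, this proves (12).

### 6.2. The vanishing statement

Let $\hat\lambda$ be $\lambda$ with its first $d$ zeros and last $d$ twos replaced by 1. Pulling $\mathcal O^\lambda$ back to $\{A\subset S_1\subset C\}$ and pushing it to $\{A\subset C\}$ gives the Schubert structure sheaf indexed by $\hat\lambda$.

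We have $\mathcal O(-D_{12})=\det(S_1/A)\otimes\det(C/S_2)^{-1}$. So it suffices to show that the same operation kills $\mathcal O^\lambda\cdot[\det S_1]$ when some 3 precedes some 4 in $u$.

By the classical K-theoretic Chevalley formula (see [BCMP2]), this class is a character times
$$\sum_{\lambda'}(-1)^{|\lambda'|-|\lambda|}\mathcal O^{\lambda'}.$$
Here $\lambda'$ runs over the strings obtained from $\lambda$ by changing any set of adjacent pairs 20 to 02.

Between such a 3 and 4, endpoints included, $\lambda$ has an adjacent pair 20. Both its letters are replaced in $\hat\lambda$. Changing this pair reverses the sign and preserves $\widehat{\lambda'}$, so the terms cancel.

From now on every 4 in $u$ precedes every 3.

### 6.3. The upper boundary

Take $Y=\mathrm{Fl}(m-d,m;n)$. In the vertex order $U,1,2,3,W;4$,
$$\sum L_{u_i}=(0,m,m+d,m+d,n;\,m),$$
$$\sum R_{v_i}=(n,n-m,n-m,n-m-d,0;\,0).$$
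Their sum is $\gamma$.

**Lemma 6.1.** With the two-slope polynomials, $\mathrm{ev}(\mathsf L_u*\mathsf R_v)$ is the pushforward to $Y=\{A\subset B\}$ of the class in parentheses in (12).

*Proof.* A subrepresentation of (11) of dimension $\sum L_{u_i}$ has $V_4=B$. Call its spaces at vertices 1 and 3 $S_2$ and $C$. Its space at vertex 2 contains $(S_2\oplus0)+B$, which has dimension $2m-\dim(S_2\cap A)\ge m+d$. So it equals this sum, and $A\subset S_2$.

These subrepresentations therefore form the smooth variety
$$\Lambda=\{A\subset S_2,B\subset C\}.$$
The class $\mathrm{ev}(\mathsf L_u*\mathsf R_v)$ is the pushforward from $\Lambda$ of the product of $\mathsf L_u$, evaluated on the subrepresentation, and $\mathsf R_v$, evaluated on the quotient.

*The quotient.* It is $\mathbb C^n\to\mathbb C^n/S_2=\mathbb C^n/S_2\to\mathbb C^n/C$. All edges on the right side of the puzzle are high. The three $R$-coefficients in Section 5.3 are positive for $\theta^{\rm hi}$. Hence $\mathsf R_v$ gives the Schubert structure sheaf indexed by $v$ on $\{S_2\subset C\}$. This is the pullback of $\mathcal O^\mu$.

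*The subrepresentation.* The edges labeled 3 or 4 on the left side are low. By (5), Proposition 3.1(b) and (10),
$$\mathsf L_2=\mathsf L_4=1,\qquad\mathsf L_0=\xi_1/\xi_2,\qquad\mathsf L_3=e_2*\mathsf L_0=\xi_1/\xi_3.$$
Let $Z\to\Lambda$ be the variety of filtrations of the subrepresentation of type $u$. It is smooth and irreducible by Section 5.1.

Let $\Delta$ be the sum of the divisors where $V_1\to V_2$ vanishes on an $L_0$-subquotient or $V_1\to V_3$ vanishes on an $L_3$-subquotient. Then $\mathsf L_u$ is the pushforward of $\mathcal O(-\Delta)$.

Let $Z'$ be the pullback, along $\mathrm{pr}_1:\mathcal M_d\to X$, of a Bott–Samelson resolution of $X^\lambda$. It remains to prove that
$$\mathcal O_Z(-\Delta)\ \text{ and }\ \mathcal O_{Z'}(-D_{12})\ \text{ have the same pushforward to }\Lambda.\tag{13}$$

*The two varieties are birational.* Put $J=\{i:u_i\in\{0,3\}\}$. Let $\Omega\subset\Lambda$ be the locus where $(A,C)$ lies in the Schubert cell $\hat\lambda$ and $p_J(S_2)\,p_J(B)\ne0$.

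Over this cell, the only $S_1\in X^\lambda$ between $A$ and $C$ is $A+(C\cap F_k)$, where $k$ is the position of the last 4 (or $0$ if $d=0$). So $Z'$ is birational to $\overline\Omega$.

Consider the dense open subset of $Z$ where all subquotients are indecomposable. There the terms of the filtration at vertices $1,4,3$ are
$$S_2\cap F_i,\qquad B\cap F_i,\qquad C\cap F_i,$$
and the term at vertex 2 is the sum of the images of the first two. These two images intersect in $A\cap F_i$. Counting dimensions shows that the underlying point lies in $\Omega$.

Conversely, these formulas define a filtration of type $u$ at every point of $\Omega$. So $Z$ is also birational to $\overline\Omega$.

*The two line bundles come from one function.* Let $f=p_J(B)/p_J(S_2)$. On $Z$, the Plücker coordinates $p_J(B)$ and $p_J(S_2)$ are the products over $i\in J$ of the maps $V_4\to W$ and $V_1\to W$ on the subquotients. Hence
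$$\operatorname{div}_Zf=\Delta'-\Delta,$$
where $\Delta'$ is defined like $\Delta$, with $V_4$ in place of $V_1$.

The variety $Z'$ is a bundle with fibre $\mathrm{Gr}(d,C/A)^2$, parametrizing $(S_2,B)$. Exchanging the two factors inverts $f$, so $\operatorname{div}f$ has no vertical component. On a general fibre, $p_J$ cuts out the reduced divisor of subspaces that are not transverse to $S_1/A$. Hence
$$\operatorname{div}_{Z'}f=D_{13}-D_{12}.$$
Both line bundles in (13) are therefore $\mathcal O(\lfloor\frac12\operatorname{div}f\rfloor)$.

*The pairs are klt.* On $Z'$, the pair with boundary $\frac12(D_{12}+D_{13})$ is locally a product of determinantal pairs with coefficient $\frac12$.

On $Z$, the pair with boundary $\frac12(\Delta+\Delta')$ is smooth-locally a product of normal crossing pairs and copies of
$$\big(\mathbb C^2\times\mathbb C^2\times(\mathbb C^2)^*,\ \tfrac12\{\varphi(x)\varphi(x')=0\}\big).$$
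Blowing up $\varphi=0$ gives a log resolution of this last pair, and the exceptional divisor has discrepancy $0$.

So both pairs are klt. Lemma 5.2, applied on a common equivariant log resolution, proves (13). ∎

### 6.4. The lower boundary

**Lemma 6.2.** Let $w$ index a Schubert variety of $Y$, and let $\nu$ be $w$ with each 1 replaced by 0. The pushforward of $\Phi_w$ to $X$ is $\mathcal O^\nu$ if no 0 follows a 1 in $w$, and is zero otherwise.

*Proof.* All bottom edges are high. By (5) and (10), $\mathsf H_0=\mathsf H_2=1$ and $\mathsf H_1=\xi_1\xi_4/(\xi_{2,1}\xi_{2,2})$. So $\Phi_w$ is the pushforward from $Z_w$ of
$$\bigotimes_{w_i=1}(B_i/B_{i-1})\otimes(A^i/A^{i-1})^{-1}.$$

The variety $Z_w$ is a tower of projective bundles over the resolution $\{B_\bullet\}$ of $X^\nu$. Starting from $A^n=B$ and decreasing $i$, one chooses a hyperplane $A^{i-1}\subset A^i$ containing $B_{i-1}$ whenever $w_i=1$. The dimension of this choice is the number of zeros after position $i$.

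The last stage of the tower corresponds to the first 1. On its fibres the line bundle is $\mathcal O(-1)$. So the pushforward vanishes if a 0 follows a 1.

Otherwise the tower is trivial, and $A^i/A^{i-1}=B_i/B_{i-1}$ whenever $w_i=1$. The line bundle is then trivial, and its pushforward is $\mathcal O^\nu$. ∎

Push Proposition 5.1 forward from $Y$ to $X$. By Lemma 6.1 and (12), the left side becomes the coefficient of $q^d$ in $\mathcal O^\lambda\star\mathcal O^\mu$. By Lemma 6.2, the right side becomes the sum stated in Theorem B. ∎

## 7. Proof of Corollary C

Let $P$ be a puzzle in Theorem B. Let $\mathrm{eq}(P)$ be its number of equivariant rhombi, and let $\rho(P)$ be the sum of $\rho$ over all its triangles.

For a path across $P$ with roots $x^{(1)},x^{(2)},\dots$, the dimension of $\widetilde{\mathrm{Rep}}$ is a constant plus $\sum_{j<k}\langle x^{(j)},x^{(k)}\rangle$. As the path moves down, this dimension drops by:

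- $0$ across an equivariant rhombus;
- $1+\rho(lr)+\rho(l'r')$ across any other rhombus;
- $\rho(lr)$ across a bottom triangle.

The total drop is $\binom n2-\mathrm{eq}(P)+\rho(P)$.

By Sections 6.3 and 6.4, after subtracting $\dim G_\gamma$, the dimensions for the top and bottom paths are
$$n^2+\dim X+nd-|\lambda|-|\mu|\qquad\text{and}\qquad\binom{n+1}2+\dim X-|\nu|.$$
Therefore
$$\mathrm{eq}(P)-\rho(P)=|\lambda|+|\mu|-|\nu|-nd.$$

It follows that $(-1)^{|\lambda|+|\mu|-|\nu|-nd}\,\mathrm{qwt}(P)$ is either zero or a product of factors $y_i/y_j$ and $y_i/y_j-1$ with $i<j$. Each such factor is a polynomial with nonnegative integer coefficients in the $y_k/y_{k+1}-1$. ∎

The same count gives $\mathrm{eq}(P)-\rho(P)=|u|+|v|-|w|$ in Theorem A, so that rule is also cancellation-free for every slope.
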